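\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,mathrsfs}

\numberwithin{equation}{subsection}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\gl}{\lambda}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\nab}{\mathbin{\nabla}}
\newcommand{\Rn}{R^{\mathrm{norm}}}

\title[Self-extensions of prime modules]{Snake modules of wild type and\\ self-extensions of prime modules}
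\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chari, Moura and Young conjectured that a finite-dimensional simple module over a quantum affine algebra is prime exactly when its space of self-extensions is one-dimensional, and they proved this in type $A_1^{(1)}$. We settle the conjecture in all untwisted types. We show that the Krull dimension of the deformation ring of a simple module is the largest possible number of its tensor factors. This proves one implication and characterizes primeness. The other implication fails in every type except $A_1^{(1)}$: every finite-dimensional commutative local algebra is a quotient of the deformation ring of some prime module. The counterexamples are analogues of snake modules, built from R-matrices with poles of high order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\scC_\fg$ be the category of finite-dimensional integrable modules over an untwisted quantum affine algebra $U_q'(\fg)$. A nontrivial simple module is \emph{prime} if it is not the tensor product of two nontrivial modules. Since every simple module is a tensor product of prime ones, recognizing prime modules is a basic problem about $\scC_\fg$. It was solved in type $A_1^{(1)}$ by Chari and Pressley \cite{CP91}, who also began its study in higher rank \cite{CP97}.

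Many prime modules are now known. The Kirillov--Reshetikhin modules are prime, and so are the modules corresponding to cluster variables in the monoidal categorifications of \cite{HL10,KKOP2}. Mukhin and Young \cite{MY} determined the prime snake modules of types $A_n^{(1)}$ and $B_n^{(1)}$, and found their \emph{extended $T$-systems}. Naoi \cite{Nao} derived both results from the invariant $\fd$, which measures the order of the poles of R-matrices, and extended them to all strong duality data of type $A$. For a recent approach through Newton polytopes, see \cite{HKLP}.

A criterion valid for all simple modules was proposed by Chari, Moura and Young \cite{CMY}. Shifting the spectral parameter gives every nontrivial simple module $V$ a nonsplit self-extension, and their conjecture is that
\[
 V \text{ is prime} \quad\Longleftrightarrow\quad \dim \Ext^1_{\scC_\fg}(V,V)=1.
\]
They proved it in type $A_1^{(1)}$. In general type they proved the implication $\Rightarrow$ for a large class of prime modules. They also showed that the right-hand side forces the Drinfeld polynomial of $V$ to be a power of that of a prime module.

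We determine the validity of both implications. It is useful to regard $\Ext^1_{\scC_\fg}(V,V)$ as the tangent space of the universal deformation ring $D_V$ of $V$. Our first result says that this ring detects primeness.

\begin{ThmA}[Theorem \ref{Thm:dimension}]
Let $V\in\scC_\fg$ be a nontrivial simple module. The Krull dimension of $D_V$ is the largest $r$ such that $V$ is a tensor product of $r$ nontrivial modules. In particular:
\begin{itemize}
\item[(i)] $V$ is prime if and only if $D_V$ has Krull dimension one;
\item[(ii)] if $\dim\Ext^1_{\scC_\fg}(V,V)=1$, then $V$ is prime.
\end{itemize}
\end{ThmA}

For a prime module, we also show that $D_V$ modulo its nilradical is a power series ring in one variable. The remaining implication therefore asserts that $D_V$ is reduced. Our second result shows that the nilpotent part of $D_V$ can in fact be arbitrarily large. Here $\bk$ denotes the base field.

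\begin{ThmB}[Theorem \ref{Thm:main}]
Assume that $\fg$ is not of type $A_1^{(1)}$. For any $n,N\geq 2$, there exist a prime module $V\in\scC_\fg$ and a surjection
\[
 D_V\twoheadrightarrow \bk[t_1,\ldots,t_n]/(t_1,\ldots,t_n)^N.
\]
In particular, $\dim\Ext^1_{\scC_\fg}(V,V)\geq n$.
\end{ThmB}

Thus the conjecture holds for $\fg$ if and only if $\fg$ is of type $A_1^{(1)}$. Already in type $A_2^{(1)}$, a prime module can admit $n$ independent deformations that are unobstructed up to any prescribed order, just as a tensor product of $n$ modules does.

Here is the idea of the construction. A snake module in \cite{Nao} is the head of a tensor product $L_1\otimes\cdots\otimes L_n$ of real simple modules, and in the prime case we have $\fd(L_i,L_{i+1})=1$. Then $L_i\otimes L_{i+1}$ has length two, and this is the starting point of the extended $T$-system. We find sequences in which $L_i\otimes L_{i+1}$ still has length two, although $\fd(L_i,L_{i+1})$ is as large as we wish. The $L_i$ are obtained by mutating a monoidal seed at vertices joined by multiple arrows. We call the resulting simple quotients \emph{snake modules of wild type}. They are prime, and their classes satisfy the extended $T$-system (Proposition \ref{Prop:prime}). If we shift the spectral parameter of $L_i$ by $1+t_i$, the two R-matrices between $L_i$ and $L_{i+1}$ compose to a multiple of $(t_i-t_{i+1})^{\fd(L_i,L_{i+1})}$. We prove that the simple quotient deforms flatly when these elements vanish.

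These relations are those of the quiver Hecke algebra \cite{KL,Rou} of a quiver with multiple arrows. Our deformation is modeled on the functor of Kang--Kashiwara--Kim \cite{KKK}, although we do not use that functor. The positivity argument with which we find composition factors is due to Hernandez and Leclerc \cite{HL10}. The seeds we need are close to the \emph{forks} of Warkentin \cite{War}, and we construct them directly.

Theorem B gives a quotient of $D_V$, and we do not determine the whole ring. The construction is effective, but we have not looked for the smallest counterexample.

Section \ref{Sec:pre} collects the known results that we use. Theorem A is proved in Section \ref{Sec:def}. Section \ref{Sec:wild} introduces snake modules of wild type, proves that they are prime, and constructs their deformations. In Section \ref{Sec:exist} we show that they exist and deduce Theorem B.

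\section{Preliminaries on quantum affine algebras}\label{Sec:pre}

\noindent\textbf{Conventions.}
\begin{itemize}
\item[(i)] The field $\bk$ is the algebraic closure of $\mathbb{C}(q)$ in the field of Puiseux series. Note that it is uncountable.
\item[(ii)] We write $[a,b]$ for the set of integers $k$ with $a\leq k\leq b$.
\item[(iii)] A \emph{local algebra} is a commutative complete local noetherian $\bk$-algebra with residue field $\bk$.
\end{itemize}

\subsection{Basic notation}

Let $\fg$ be an untwisted affine Lie algebra, and let $I_0$ be the index set of its underlying simple Lie algebra. Weights are ordered by the dominance order of the latter. We denote by $K(\scC_\fg)$ the Grothendieck ring and by $[M]$ the class of $M$. This ring is a polynomial ring in the classes of the fundamental modules \cite{FR}.

Let $A$ be a commutative $\bk$-algebra and $z\in A^\times$. For $M\in\scC_\fg$, we write $M_z$ for $A\otimes M$ with the actions of $e_0$ and $f_0$ multiplied by $z$ and $z^{-1}$, respectively. Tensor products of such modules are taken over $A$.

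A simple module $V$ has a highest weight $\gl(V)$, which has multiplicity one. There are elements $\mathsf{p}_{i,r}\in U_q'(\fg)$, for $i\in I_0$ and $r\geq 0$, such that $\sum_r \mathsf{p}_{i,r}u^r$ acts on this weight space by the \emph{Drinfeld polynomial} $P_i^V(u)$. It has constant term $1$ and degree $\langle h_i,\gl(V)\rangle$. Put $P^V=(P_i^V)_{i\in I_0}$.

\begin{Prop}[\cite{CP95,Cha}]\label{Prop:Drinfeld}\
\begin{itemize}
\item[(i)] A simple module $V$ is determined up to isomorphism by $P^V$.
\item[(ii)] If $M_1,\ldots,M_s$ are simple, then $\sum_r\mathsf{p}_{i,r}u^r$ acts on the top weight space of $\bigotimes_j (M_j)_{z_j}$ by $\prod_j P_i^{M_j}(z_ju)$.
\item[(iii)] There is a countable subgroup $\Gamma\subseteq\bk^\times$ with the following property. If $M,N$ are simple and no ratio of a root of $P^M$ to a root of $P^N$ lies in $\Gamma$, then $M\otimes N$ is simple.
\end{itemize}
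\end{Prop}

We denote by $\bm{m}(V)\in\Z^{\oplus(I_0\times\bk^\times)}$ the vector whose $(i,a)$-entry is the multiplicity of $a$ as a root of $P_i^V$.

\subsection{R-matrices and invariants}

A simple module $M$ is \emph{real} if $M\otimes M$ is simple. The head of $M\otimes N$ is denoted by $M\nab N$.

Let $M,N$ be simple modules with highest weight vectors $v,w$. Over $\bk(z_1,z_2)$ the module $M_{z_1}\otimes N_{z_2}$ is simple, and there is a unique isomorphism
\[
 \Rn_{M,N}(z_2/z_1)\colon M_{z_1}\otimes N_{z_2}\longrightarrow N_{z_2}\otimes M_{z_1}
\]
sending $v\otimes w$ to $w\otimes v$. These normalized R-matrices satisfy the Yang--Baxter equation, and $\Rn_{M,N}(z)$ is inverse to $\Rn_{N,M}(z^{-1})$. Let $d_{M,N}(z)$ be the denominator of $\Rn_{M,N}(z)$, and put
\[
 \br_{M,N}=\big(d_{M,N}(z)\Rn_{M,N}(z)\big)\big|_{z=1}\colon M\otimes N\to N\otimes M.
\]
This is a nonzero homomorphism, and it sends $v\otimes w$ to $d_{M,N}(1)\,w\otimes v$. The integer $\fd(M,N)=\fd(N,M)$ is the vanishing order of $d_{M,N}(z)d_{N,M}(z)$ at $z=1$.

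\begin{Prop}[{\cite{KKKO,KKOP1}; see also \cite[Section 3]{Nao}}]\label{Prop:R}
Let $M,N,X$ be simple modules.
\begin{itemize}
\item[(i)] Suppose that $M$ or $N$ is real. Then $M\otimes N$ has a simple head and a simple socle. The image of $\br_{M,N}$ is the socle of $N\otimes M$, and it is isomorphic to $M\nab N$. Moreover, $M\otimes N$ is simple if and only if $\fd(M,N)=0$.
\item[(ii)] Every composition factor $S$ of $M\otimes N$ satisfies $\fd(S,X)\leq\fd(M,X)+\fd(N,X)$. Equality holds if $M\otimes N$ is simple.
\end{itemize}
\end{Prop}

\subsection{Monoidal seeds}\label{Sub:seeds}

We consider finite quivers without loops or $2$-cycles, whose vertices are either mutable or frozen. Let $b_{fg}$ be the number of arrows $f\to g$ minus the number of arrows $g\to f$. The mutation at a mutable vertex $k$ changes the sign of $b_{fg}$ if $k\in\{f,g\}$, and otherwise replaces it by
\begin{equation}\label{eq:mutation}
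 b_{fg}+[b_{fk}]_+[b_{kg}]_+-[-b_{fk}]_+[-b_{kg}]_+,
\end{equation}
where $[b]_+=\max(b,0)$. Arrows between frozen vertices are ignored. For a mutable vertex $k$, put $\bm{b}_k=(b_{fk})_f$.

In \cite{KKOPpbw,KKOP2}, a simple Lie algebra $\sg$ of type $ADE$ is attached to $\fg$. Its rank is at least two unless $\fg$ is of type $A_1^{(1)}$. Fix a strong duality datum arising from a $Q$-datum, and a reduced word of the longest element of the Weyl group of $\sg$. The word extends to a sequence $(i_k)_{k\in\Z}$ in which any $\ell(w_0)$ consecutive letters form a reduced word. Let $S_k$ ($k\in\Z$) be the corresponding affine cuspidal modules. For $l>0$, let $\scC^{[1,l]}$ be the monoidal Serre subcategory of $\scC_\fg$ generated by $S_1,\ldots,S_l$.

For $s\in\Z$, let $s^-$ be the largest $t<s$ with $i_t=i_s$. Define a quiver $Q_l$ on $[1,l]$ by drawing an arrow $s\to t$ when $t=s^-$, and also when $s^-<t^-<s<t$ and $i_s,i_t$ are adjacent. The first occurrence of each letter is frozen.

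\begin{Thm}[{\cite[Section 6]{KKOPpbw}, \cite[Section 6]{KKOP1}, \cite[Main Theorem 3]{KKOP2}}]\label{Thm:KKOP}
The ring $K(\scC_\fg)$ is a polynomial ring over $K(\scC^{[1,l]})$. The latter is a cluster algebra with non-inverted frozen variables, whose initial quiver is $Q_l$ up to reversing all arrows. Each of its seeds has the following properties.
\begin{itemize}
\item[(i)] The cluster variables $x_f$ are classes of real simple modules $X_f$, and all tensor products of the $X_f$ are simple.
\item[(ii)] The vectors $\bm{b}_k$, for $k$ mutable, are linearly independent.
\item[(iii)] Let $L_k$ be the module that replaces $X_k$ under the mutation at $k$. There is an exact sequence
\[
 0\to X_k^-\to L_k\otimes X_k\to X_k^+\to 0,\qquad\text{where}\quad X_k^\pm=\bigotimes_f X_f^{\otimes[\pm b_{fk}]_+}.
\]
\end{itemize}
\end{Thm}

We call these seeds \emph{monoidal seeds}. Fix one, and write $x^{\bm{a}}=\prod_f x_f^{a_f}$. For a mutable vertex $k$, put
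\[
 u_k=[X_k^+]/x_k,\qquad v_k=[X_k^-]/x_k.
\]
These are Laurent monomials, and they satisfy
\begin{equation}\label{eq:uv}
 [L_k]=u_k+v_k,\qquad u_k/v_k=x^{\bm{b}_k}.
\end{equation}
Exactly one of $X_k^+$ and $X_k^-$ has highest weight $\gl(L_k)+\gl(X_k)$. We call the corresponding symbol $+$ or $-$ the \emph{sign} of $k$.

By the Laurent phenomenon, every element of $K(\scC^{[1,l]})$ is a Laurent polynomial in the $x_f$.

\begin{Lem}\label{Lem:Laurent}
Let $M\in\scC^{[1,l]}$.
\begin{itemize}
\item[(i)] The Laurent polynomial $[M]$ has nonnegative coefficients. If $M$ is simple and $x^{\bm{a}}$ occurs in $[M]$, then $\sum_f a_f\gl(X_f)\leq\gl(M)$.
\item[(ii)] Let $f$ be a vertex and $e>0$. Let $y$ be the sum of the terms of $[M]$ in which $x_f$ has exponent $-e$. If $f$ is frozen, then $y=0$. If $f$ is mutable, then $(1+x^{\bm{b}_f})^e$ divides $y$ in the Laurent polynomial ring.
\end{itemize}
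\end{Lem}

\begin{proof}
(i) We follow \cite[Proposition 2.2]{HL10}. Choose a tensor product $X$ of the $X_f$ such that $[M\otimes X]$ is a polynomial. Distinct monomials are classes of nonisomorphic simple modules. Hence the coefficients of this polynomial are the composition multiplicities of $M\otimes X$. If $M$ is simple, all weights of $M\otimes X$ are at most $\gl(M)+\gl(X)$, which gives the second assertion.

(ii) The frozen case is \cite[Proposition 11.2]{FZ}. In the mutable case, substitute $x_f=([X_f^+]+[X_f^-])/[L_f]$ and use that $[M]$ is also a Laurent polynomial in the mutated cluster.
\end{proof}

\section{Primeness and deformation rings}\label{Sec:def}

\emph{In this section, $V\in\scC_\fg$ is a nontrivial simple module of highest weight $\gl$.}

\subsection{Deformation rings}

Let $\mathcal{X}$ be the affine scheme whose $A$-points are the $A$-linear actions of $U_q'(\fg)$ on $A\otimes V$ in which the Cartan part acts as it does on $V$. It is of finite type, since such an action is determined by the matrices of the $e_i$ and $f_i$. The group $G=\big(\prod_\mu GL(V_\mu)\big)/\bk^\times$ acts on $\mathcal{X}$ by conjugation. The open subscheme of simple modules is a principal $G$-bundle over a scheme $\cM$ of finite type \cite{Pro,King}. The $\bk$-points of $\cM$ are the isomorphism classes of simple modules with the same weight multiplicities as $V$.

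\begin{Def}
The \emph{deformation ring} $D_V$ is the completed local ring of $\cM$ at $V$.
\end{Def}

A \emph{deformation} of $V$ over a local algebra $A$ is an $A$-point of $\mathcal{X}$ that reduces to $V$. Isomorphism classes of deformations correspond to local homomorphisms $D_V\to A$. Taking $A=\bk[\varepsilon]/(\varepsilon^2)$, we see that the tangent space of $D_V$ is $\Ext^1_{\scC_\fg}(V,V)$.

Let $\cP_\gl$ be the affine variety of tuples $(P_i)_{i\in I_0}$, where $P_i$ is a polynomial with constant term $1$ and degree exactly $\langle h_i,\gl\rangle$. The eigenvalues of the $\mathsf{p}_{i,r}$ on the weight space of weight $\gl$ are $G$-invariant regular functions on $\mathcal{X}$. Hence Drinfeld polynomials define a morphism
\[
 \pi\colon\cM\to\cP_\gl.
\]
It is injective on $\bk$-points by Proposition \ref{Prop:Drinfeld} (i).

\begin{Lem}\label{Lem:finite}
Let $\bm{N}=(N_1,\ldots,N_s)$ be a sequence of nontrivial simple modules whose highest weights add up to $\gl$. Then the morphism
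\[
 \phi_{\bm{N}}\colon(\bk^\times)^s\to\cP_\gl,\qquad (a_1,\ldots,a_s)\mapsto\prod_jP^{N_j}(a_ju),
\]
is finite. In particular, its image $C_{\bm{N}}$ is closed and has dimension $s$.
\end{Lem}

\begin{proof}
Fix $j$, and choose $i$ such that $P_i^{N_j}$ has a root $\gamma$. Then $\gamma a_j^{-1}$ is a root of the $i$-th component of $\phi_{\bm{N}}(a)$. The leading and constant coefficients of this component are units in the coordinate ring of $\cP_\gl$. Hence both $a_j$ and $a_j^{-1}$ are integral over that ring.
\end{proof}

\subsection{A criterion for primeness}

Let $r(V)$ be the largest $r$ such that $V$ is a tensor product of $r$ nontrivial modules. Such factors are necessarily simple.

\begin{Thm}\label{Thm:dimension}
We have
\[
 r(V)=\dim D_V\leq\dim\Ext^1_{\scC_\fg}(V,V).
\]
If $V$ is prime, the quotient of $D_V$ by its nilradical is isomorphic to $\bk[[t]]$.
\end{Thm}

\begin{proof}
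The inequality holds because the Krull dimension is at most the dimension of the tangent space.

Suppose that $V\cong N_1\otimes\cdots\otimes N_r$ with all $N_j$ nontrivial. The module $\bigotimes_j(N_j)_{a_j}$ is simple for $a$ in an open neighborhood $O$ of $(1,\ldots,1)$ in $(\bk^\times)^r$. This gives a morphism $O\to\cM$ whose composite with $\pi$ is $\phi_{\bm{N}}$. It has finite fibers by Lemma \ref{Lem:finite}. Therefore $\dim D_V\geq r$.

Conversely, let $Z$ be an irreducible component of $\cM$ containing $V$. Let $\mathcal{N}$ be the set of sequences $\bm{N}$ as in Lemma \ref{Lem:finite} such that all roots of all $P^{N_j}$ lie in $\Gamma$ and
\begin{equation}\label{eq:dim}
 \prod_j\dim N_j=\dim V.
\end{equation}
This set is countable. Given a point of $\cM$, group the roots of its Drinfeld polynomials into cosets of $\Gamma$. By Proposition \ref{Prop:Drinfeld}, the corresponding module is of the form $\bigotimes_j(N_j)_{a_j}$ with $\bm{N}\in\mathcal{N}$. Thus the closed subsets $\pi^{-1}(C_{\bm{N}})$, for $\bm{N}\in\mathcal{N}$, cover the $\bk$-points of $\cM$.

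An irreducible variety over an uncountable algebraically closed field is not a countable union of proper closed subsets. So $Z\subseteq\pi^{-1}(C_{\bm{N}})$ for a single $\bm{N}=(N_1,\ldots,N_s)\in\mathcal{N}$. As $\pi$ is injective, we get $\dim Z\leq s$. Moreover, $P^V=\phi_{\bm{N}}(a)$ for some $a$, so $V$ is a composition factor of $\bigotimes_j(N_j)_{a_j}$. By \eqref{eq:dim}, it is the whole module. Hence $\dim Z\leq s\leq r(V)$, and the equality is proved.

If $V$ is prime, then $s=1$, and the closed set $\pi^{-1}(C_{\bm{N}})$ is the orbit $\{V_a\mid a\in\bk^\times\}$. This orbit is a smooth curve, and we have shown that it contains every component through $V$. The last assertion follows.
\end{proof}

\section{Snake modules of wild type}\label{Sec:wild}

\emph{In this section we fix a monoidal seed of $\scC^{[1,l]}$ and use the notation of Subsection \ref{Sub:seeds}.}

\subsection{Wild snakes and short exact sequences}

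\begin{Def}
A sequence $(k_1,\ldots,k_n)$ of mutable vertices is a \emph{wild snake} if it satisfies the following conditions.
\begin{itemize}
\item[(W1)] We have $b_{k_ik_j}\geq 2$ for all $i<j$.
\item[(W2)] For every vertex $f$, there is $c\in[0,n]$ such that $b_{fk_i}\leq 0$ for $i\leq c$ and $b_{fk_i}\geq 0$ for $i>c$.
\item[(W3)] The vertices $k_1,\ldots,k_n$ all have the same sign.
\end{itemize}
\end{Def}

For $f=k_c$, condition (W2) follows from (W1). Any subsequence of a wild snake is again a wild snake. For the rest of this section we fix a wild snake with $n\geq 2$, and we rename its vertices $1,\ldots,n$.

Let $i<j$. By (W1), $x_i$ divides $[X_j^+]$ and $x_j$ divides $[X_i^-]$. Hence $v_iu_j$ has no negative exponents, so it is the class of a simple module $Z_{ij}$.

\begin{Lem}\label{Lem:pair}
Let $1\leq i<j\leq n$.
\begin{itemize}
\item[(i)] We have $\fd(L_i,L_j)\geq b_{ij}$.
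\item[(ii)] There is a short exact sequence
\[
 0\to Z_{ij}\to L_i\otimes L_j\to L_i\nab L_j\to 0,
\]
in which $Z_{ij}$ is the image of $\br_{L_j,L_i}$.
\item[(iii)] We have $d_{L_i,L_j}(1)\neq0$, and $(z-1)^{b_{ij}}$ divides $d_{L_j,L_i}(z)$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) By Theorem \ref{Thm:KKOP}, we have $\fd(X_f,L_i)=0$ for $f\neq i$, and $\fd(X_i,L_i)\geq1$. Apply Proposition \ref{Prop:R} (ii) to the composition factor $X_j^+$ of $L_j\otimes X_j$. We obtain
\[
 b_{ij}\leq b_{ij}\,\fd(X_i,L_i)=\fd(X_j^+,L_i)\leq\fd(L_j,L_i)+\fd(X_j,L_i)=\fd(L_i,L_j).
\]

(ii) We have
\[
 [L_i][L_j]=u_iu_j+u_iv_j+v_iv_j+v_iu_j,
\]
and the four terms are distinct by \eqref{eq:uv} and Theorem \ref{Thm:KKOP} (ii). By Lemma \ref{Lem:Laurent} (i), the composition factors of $L_i\otimes L_j$ give a partition of these terms.

The variable $x_i$ has a negative exponent only in $u_iv_j$ and $v_iv_j$. By Lemma \ref{Lem:Laurent} (ii), these two terms belong to the same factor. Looking at $x_j$, we see in the same way that $u_iu_j$ and $u_iv_j$ belong to the same factor. By (i), the module $L_i\otimes L_j$ is not simple. Hence it has exactly two composition factors: $Z_{ij}$, and a module $H$ of class $u_iu_j+u_iv_j+v_iv_j$.

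We next identify the head. The module $L_j\otimes X_i\cong X_i\otimes L_j$ is simple and $L_i$ is real, so $L_i\otimes L_j\otimes X_i$ has a simple head. This tensor product surjects onto $X_i^+\otimes L_j$, which is simple because $X_j$ is not a factor of $X_i^+$. Therefore the nonzero quotient $(L_i\nab L_j)\otimes X_i$ also surjects onto $X_i^+\otimes L_j$. The class of the latter module has two terms, while the class of the simple module $Z_{ij}\otimes X_i$ has only one. So $L_i\nab L_j\cong H$. It follows that $Z_{ij}$ is the socle, which is the image of $\br_{L_j,L_i}$.

(iii) Give $x_f$ the weight $\gl(X_f)$. By (W3), one of $u_iu_j$ and $v_iv_j$ has weight $\gl(L_i)+\gl(L_j)$. Lemma \ref{Lem:Laurent} (i) shows that this is the highest weight of $H$. Since the image of $\br_{L_i,L_j}$ is isomorphic to $H$, this map is nonzero on the top weight space. Hence $d_{L_i,L_j}(1)\neq0$. The second assertion now follows from (i).
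\end{proof}

\subsection{Primeness and extended $T$-systems}

Put $\bL=L_1\otimes\cdots\otimes L_n$. For $i\in[1,n-1]$, let $K_i\subseteq\bL$ be the submodule obtained by replacing $L_i\otimes L_{i+1}$ with $Z_{i,i+1}$. The associated \emph{snake module of wild type} is
\[
 \bS=\bL/(K_1+\cdots+K_{n-1}).
\]
We write $\bS[a,b]$ for the module associated with the subsequence $(a,\ldots,b)$. It is $L_a$ if $a=b$, and the trivial module if $a>b$. Finally, put
\[
 T_c=u_1\cdots u_c\,v_{c+1}\cdots v_n\qquad(c\in[0,n]).
\]

\begin{Prop}\label{Prop:prime}\
\begin{itemize}
\item[(i)] The module $\bS$ is simple, of highest weight $\sum_k\gl(L_k)$, and $[\bS]=T_0+\cdots+T_n$.
\item[(ii)] The module $\bS$ is prime.
\item[(iii)] In $K(\scC_\fg)$, we have
\[
 \big[\bS[1,n-1]\big]\big[\bS[2,n]\big]=[\bS]\big[\bS[2,n-1]\big]+\prod_{i=1}^{n-1}[Z_{i,i+1}].
\]
\end{itemize}
\end{Prop}

\begin{proof}
The exponent of $x_f$ in $T_c$ is
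\[
 \sum_{k\leq c}[b_{fk}]_++\sum_{k>c}[-b_{fk}]_+-\delta,
\]
where $k$ runs over $[1,n]$, and $\delta$ is $1$ if $f\in[1,n]$ and $0$ otherwise. Conditions (W1) and (W2) therefore give the following.
\begin{itemize}
\item[(a)] If $f\in[1,n]$, then $x_f$ has exponent $-1$ in $T_{f-1}$ and $T_f$, and a nonnegative exponent in every other $T_c$.
\item[(b)] If $f\notin[1,n]$, then the smallest exponent of $x_f$ in $T_0,\ldots,T_n$ is $0$.
\end{itemize}
Since $T_c/T_{c-1}=x^{\bm{b}_c}$, the exponent vectors of $T_0,\ldots,T_n$ are affinely independent.

(i) The class $[\bL]=\prod_k(u_k+v_k)$ is a sum of $2^n$ distinct Laurent monomials. By Lemma \ref{Lem:Laurent} (i), the composition factors of $\bL$ are pairwise nonisomorphic, and they give a partition of these monomials. Hence a composition factor occurs in $\bS$ if and only if it occurs in no $K_i$. The terms of $[K_i]$ are the products in which $v_i$ and $u_{i+1}$ are both chosen. The remaining products are $T_0,\ldots,T_n$, which proves the formula for $[\bS]$.

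By (a) and Lemma \ref{Lem:Laurent} (ii), the terms $T_{k-1}$ and $T_k$ belong to the same composition factor of $\bS$ for every $k$. So $\bS$ is simple. By (W3), either $T_0$ or $T_n$ has weight $\sum_k\gl(L_k)$. This is then the highest weight of $\bS$ by Lemma \ref{Lem:Laurent} (i).

(ii) The module $\bS$ is nontrivial by (i). Suppose that $\bS\cong M\otimes N$. Then $M$ and $N$ are simple. Since $K(\scC_\fg)$ is a polynomial ring over the domain $K(\scC^{[1,l]})$, their classes lie in $K(\scC^{[1,l]})$. Thus $M,N\in\scC^{[1,l]}$, and Lemma \ref{Lem:Laurent} applies to them. In particular, no cancellation occurs in the product $[M][N]$.

Suppose that $[M]$ has distinct terms $x^{\bm{a}},x^{\bm{a}'}$ and that $[N]$ has distinct terms $x^{\bm{c}},x^{\bm{c}'}$. Then
\[
 (\bm{a}+\bm{c})+(\bm{a}'+\bm{c}')=(\bm{a}+\bm{c}')+(\bm{a}'+\bm{c})
\]
is a nontrivial affine relation among the exponent vectors of $[\bS]$, which is impossible. We may therefore assume that $[M]=x^{\bm{a}}$. All entries of $\bm{a}$ are nonnegative by Lemma \ref{Lem:Laurent} (ii).

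Assume that $a_f>0$ for some $f$. We apply Lemma \ref{Lem:Laurent} (ii) to the terms of $[N]=x^{-\bm{a}}[\bS]$ with the smallest exponent of $x_f$.

If $f\in[1,n]$, this exponent is at most $-2$ by (a). Then $(1+x^{\bm{b}_f})^2$ divides $T_{f-1}+T_f=T_{f-1}(1+x^{\bm{b}_f})$, which is absurd.

If $f\notin[1,n]$, this exponent is negative by (b). Then $f$ is mutable, and $1+x^{\bm{b}_f}$ divides a nonempty sum of some of the $T_c$. Such a sum must have two exponent vectors that differ by a nonzero multiple of $\bm{b}_f$. Hence $\bm{b}_f$ lies in the span of $\bm{b}_1,\ldots,\bm{b}_n$, contrary to Theorem \ref{Thm:KKOP} (ii).

We conclude that $\bm{a}=0$, so $M$ is trivial.

(iii) The formula in (i) gives
\[
 \big[\bS[a,b]\big]=\big[\bS[a,b-1]\big][L_b]-\big[\bS[a,b-2]\big][Z_{b-1,b}]\qquad(a<b).
\]
So $\big[\bS[a,b]\big]$ is the determinant of the tridiagonal matrix with diagonal entries $[L_k]$, superdiagonal entries $[Z_{k,k+1}]$ and subdiagonal entries $1$. The assertion is the Desnanot--Jacobi identity for this matrix with $(a,b)=(1,n)$.
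\end{proof}

\subsection{Deformations of snake modules}

\begin{Thm}\label{Thm:deform}
There is a surjective homomorphism from $D_{\bS}$ to
\[
 A=\bk[[t_1,\ldots,t_n]]\Big/\big((t_i-t_{i+1})^{b_{i,i+1}}\bigm| 1\leq i<n\big).
\]
\end{Thm}

\begin{proof}
Let $\fm$ be the maximal ideal of $A$. Put $z_k=1+t_k$ and $\widetilde{L}_k=(L_k)_{z_k}$. For $i<j$, Lemma \ref{Lem:pair} (iii) shows that $d_{L_i,L_j}(z_j/z_i)$ is a unit of $A$. Hence we have homomorphisms of $A\otimes U_q'(\fg)$-modules
\begin{align*}
 R_{ij}&=\Rn_{L_i,L_j}(z_j/z_i)\colon\widetilde{L}_i\otimes\widetilde{L}_j\to\widetilde{L}_j\otimes\widetilde{L}_i,\\
 r_{ji}&=\big(d_{L_j,L_i}\Rn_{L_j,L_i}\big)(z_i/z_j)\colon\widetilde{L}_j\otimes\widetilde{L}_i\to\widetilde{L}_i\otimes\widetilde{L}_j.
\end{align*}
The composite $R_{ij}\circ r_{ji}$ is multiplication by $d_{L_j,L_i}(z_i/z_j)$. By the same lemma, this is a multiple of $(t_i-t_j)^{b_{ij}}$. Therefore
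\begin{equation}\label{eq:zero}
 R_{i,i+1}\circ r_{i+1,i}=0\qquad(1\leq i<n).
\end{equation}

Let $\widetilde{\bL}=\widetilde{L}_1\otimes\cdots\otimes\widetilde{L}_n$. Let $\widetilde{K}_i\subseteq\widetilde{\bL}$ be the image of $r_{i+1,i}$ tensored with the identity on the other factors, and put
\[
 \widetilde{\bS}=\widetilde{\bL}/(\widetilde{K}_1+\cdots+\widetilde{K}_{n-1}).
\]
The map $r_{i+1,i}$ reduces to $\br_{L_{i+1},L_i}$ modulo $\fm$. Hence $\widetilde{\bS}/\fm\widetilde{\bS}\cong\bS$ by Lemma \ref{Lem:pair} (ii).

\smallskip
\noindent\textit{Claim 1. The $A$-module $\widetilde{\bS}$ is free.}

Compose the maps $R_{ij}$ along a reduced word of the longest permutation. This gives
\[
 R\colon\widetilde{\bL}\to\widetilde{L}_n\otimes\cdots\otimes\widetilde{L}_1.
\]
By the Yang--Baxter equation, $R$ does not depend on the reduced word. For each $i$, we may therefore arrange that $R_{i,i+1}$ is applied first. By \eqref{eq:zero}, $R$ vanishes on every $\widetilde{K}_i$, so it factors through $\widetilde{\bS}$.

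The map $R$ sends the product of the highest weight vectors to their product in the reverse order. So the induced map $\bS\to L_n\otimes\cdots\otimes L_1$ is nonzero, and it is injective because $\bS$ is simple. By Nakayama's lemma, a basis of $\bS$ lifts to a surjection $\psi\colon A^{\dim\bS}\to\widetilde{\bS}$. The map $R\circ\psi$ between free $A$-modules is injective modulo $\fm$. It thus has an invertible maximal minor, and is injective. Hence $\psi$ is an isomorphism, and Claim 1 is proved.

\smallskip
Consequently $\widetilde{\bS}$ is a deformation of $\bS$, and it defines a homomorphism $D_{\bS}\to A$.

\smallskip
\noindent\textit{Claim 2. The vectors $\bm{m}(L_1),\ldots,\bm{m}(L_n)$ are linearly independent over $\bk$.}

The integer vectors $\bm{m}(X_f)$ are linearly independent. Indeed, an integral relation among them would give two distinct monomials in the $x_f$ whose simple modules have the same Drinfeld polynomials. If $\pm$ is the common sign in (W3), then
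\[
 \bm{m}(L_k)=-\bm{m}(X_k)+\sum_f[\pm b_{fk}]_+\,\bm{m}(X_f).
\]
By (W1), the coefficients of $\bm{m}(X_1),\ldots,\bm{m}(X_n)$ in these expressions form a triangular matrix with $-1$ on the diagonal. This proves Claim 2.

\smallskip
A local homomorphism of local algebras is surjective if it induces an injection of tangent spaces. Since $b_{i,i+1}\geq2$, the tangent vectors of $A$ are the maps $t_k\mapsto c_k\varepsilon$ with $(c_k)\in\bk^n$ arbitrary. Suppose that the corresponding deformation of $\bS$ over $\bk[\varepsilon]/(\varepsilon^2)$ is trivial. By Proposition \ref{Prop:prime} (i), the top weight space of $\widetilde{\bS}$ is that of $\widetilde{\bL}$. So Proposition \ref{Prop:Drinfeld} (ii) gives
\[
 \prod_kP_i^{L_k}\big((1+c_k\varepsilon)u\big)=\prod_kP_i^{L_k}(u)\qquad(i\in I_0).
\]
Comparing the coefficients of $\varepsilon$, we find
\[
 \sum_kc_k\,\frac{(P_i^{L_k})'(u)}{P_i^{L_k}(u)}=0\qquad(i\in I_0).
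\]
Taking residues yields $\sum_kc_k\bm{m}(L_k)=0$. By Claim 2, all the $c_k$ vanish, as required.
\end{proof}

\begin{Exa}
Let $n=2$ and $b=b_{12}$. Then $\bS=L_1\nab L_2$ has class $v_1v_2+u_1v_2+u_1u_2$, and $D_{\bS}$ surjects onto $\bk[[t_1,t_2]]/\big((t_1-t_2)^b\big)$. Shifting $L_1$ and $L_2$ separately gives two independent self-extensions of the prime module $\bS$.

In this case, (W2) says that the arrows $1\to2$ lie in no oriented triangle. If there were arrows $2\to f\to1$, then $x_f$ would divide all three terms of $[\bS]$, and the proof of primeness would break down. This is why finding a multiple arrow is only the first step of the next section.
\end{Exa}

\section{Existence of wild snakes}\label{Sec:exist}

\subsection{Mutations at a multiple arrow}

This subsection concerns quivers only. A \emph{pivot} is an ordered pair $(p,p')$ of mutable vertices with $m:=b_{pp'}\geq3$. For any other vertex $f$, put
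\[
 \alpha_f=b_{p'f},\qquad\beta_f=b_{fp}.
\]
We say that $f$ is \emph{attached} if $(\alpha_f,\beta_f)\neq(0,0)$. The pivot is \emph{stable} if $0<\alpha_f\leq\beta_f$ for every attached $f$.

A \emph{turn} consists of mutating at $p$ and then exchanging the names $p$ and $p'$. It preserves $m$. By \eqref{eq:mutation}, its effect for $f,g$ outside the pivot is
\begin{align}
 (\alpha_f,\beta_f)&\mapsto(\beta_f,\ m[\beta_f]_+-\alpha_f),\label{eq:turn1}\\
 b_{fg}&\mapsto b_{fg}+[\beta_f]_+[-\beta_g]_+-[-\beta_f]_+[\beta_g]_+.\label{eq:turn2}
\end{align}

\begin{Lem}\label{Lem:turn}\
\begin{itemize}
\item[(i)] Turns preserve the set of attached vertices, and any pivot becomes stable after finitely many turns.
\item[(ii)] Further turns keep a stable pivot stable and leave all $b_{fg}$ with $f,g$ outside the pivot unchanged. They make $\alpha_f$ and $\beta_f$ tend to infinity for every attached $f$.
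\end{itemize}
\end{Lem}

\begin{proof}
The map \eqref{eq:turn1} is a bijection of $\Z^2$ fixing the origin, so attachment is preserved. Let $f$ be attached, and let $(a_s,a_{s+1})$ be its pair after $s$ turns. Then $a_{s+1}=m[a_s]_+-a_{s-1}$.

If $a_s>0$ and $a_s\geq a_{s-1}$, then $a_{s+1}\geq2a_s$, and the sequence increases to infinity from there on. Suppose that there is no such $s$. Then the positive terms form a strictly decreasing initial segment, so $a_s\leq0$ for all large $s$. The recursion becomes $a_{s+1}=-a_{s-1}$, which forces $a_s=0$ for all large $s$. This contradicts attachment. The remaining assertion follows from \eqref{eq:turn2}, since all $\beta_f$ are nonnegative for a stable pivot.
\end{proof}

The next proposition is a variant of Warkentin's theorem that a connected mutation-infinite quiver is mutation equivalent to a fork \cite{War}. Our version also controls the frozen vertices.

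\begin{Prop}\label{Prop:fork}
Let $r,N\geq2$. Suppose that a quiver has a connected mutation-infinite full subquiver consisting of at least $r+2$ mutable vertices. After a suitable sequence of mutations, there are mutable vertices $k_1,\ldots,k_r$ such that:
\begin{itemize}
\item[(i)] $b_{k_ik_j}\geq N$ for all $i<j$;
\item[(ii)] for every other vertex $f$, the integers $b_{fk_1},\ldots,b_{fk_r}$ are all nonnegative or all nonpositive.
\end{itemize}
\end{Prop}

\begin{proof}
We mutate only in the connected component of the mutable part that contains the given subquiver. Vertices neither in nor adjacent to this component never become adjacent to it, so we may delete them. Then the mutable part is connected, and every frozen vertex has a mutable neighbor. Mutations preserve both properties. An infinite mutation class has unbounded arrow multiplicities, so we may also assume that there is a pivot.

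We use the following operation. Starting from a stable pivot, turn until $\alpha_g$ and $\beta_g$ are very large for all attached $g$. By Lemma \ref{Lem:turn} (ii), this changes neither $m$ nor the arrows outside the pivot. Now mutate at an attached mutable vertex $f$, and exchange the names $p$ and $p'$. By \eqref{eq:mutation}, we obtain a pivot of multiplicity $m'=\alpha_f\beta_f-m\geq3$. The new pairs are
\begin{equation}\label{eq:move}
 (\beta_f,\alpha_f)\ \text{ for }f,\qquad(-\beta_g',-\alpha_g')\ \text{ for }g\neq f,
\end{equation}
where
\[
 \alpha_g'=\alpha_g+\alpha_f[b_{fg}]_+,\qquad\beta_g'=\beta_g+[b_{gf}]_+\beta_f.
\]
Finally, turn until the pivot is stable again. We call this operation the \emph{move at $f$}.

\smallskip
\noindent\textit{Claim 1. We may assume that the pivot is stable and that all other vertices are attached.}

Make the pivot stable. If some vertex is not attached, then by connectedness there is an unattached vertex $g$ adjacent to an attached mutable vertex $f$. By \eqref{eq:move}, the move at $f$ attaches $g$ and detaches no vertex. Repeating this proves Claim 1.

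\smallskip
\noindent\textit{Claim 2. Under this assumption, the move at $f$ acts on the full subquiver outside the pivot as the mutation at $f$, followed by adding $\alpha_f\alpha_g'$ to $b_{fg}$ for every $g\neq f$.}

Consider the turns that follow the mutation at $f$. The second entry of the pair \eqref{eq:move} is positive for $f$ and negative for every $g\neq f$. By \eqref{eq:turn2}, the first turn adds $\alpha_f\alpha_g'$ to $b_{fg}$ and changes nothing else outside the pivot. After this turn, the pairs are
\[
 (\alpha_f,\ m'\alpha_f-\beta_f)\ \text{ for }f,\qquad(-\alpha_g',\ \beta_g')\ \text{ for }g\neq f.
\]
In each pair the second entry is positive and at least the first. For $f$, this holds as soon as $\alpha_f\geq2$ and $\beta_f>m$. The property is preserved by \eqref{eq:turn1}, so the later turns change nothing outside the pivot. This proves Claim 2.

\smallskip
The products $\alpha_f\alpha_g'$ can be made arbitrarily large. We may therefore arrange that $b_{fg}\geq N$ after the move at $f$, for all $g\neq f$ outside the pivot.

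Choose distinct mutable vertices $k_1,\ldots,k_r$ outside the pivot, and perform the moves at $k_r,k_{r-1},\ldots,k_1$ in this order. We show by descending induction on $j$ that, after the move at $k_j$,
\begin{equation}\label{eq:induction}
 b_{k_ig}\geq N\qquad\text{for all }i\geq j\text{ and }g\notin\{p,p',k_j,\ldots,k_i\}.
\end{equation}
The case $i=j$ has just been arranged. Let $i>j$. Before the move at $k_j$, we have $b_{k_ik_j}>0$ and $b_{k_ig}\geq N$ by the induction hypothesis. Then \eqref{eq:mutation} shows that the mutation at $k_j$ does not decrease $b_{k_ig}$. By Claim 2, the rest of the move leaves it unchanged. This proves \eqref{eq:induction}.

For $j=1$, we obtain (i), and also (ii) for the vertices outside the pivot. For $p$ and $p'$, assertion (ii) follows from stability.
\end{proof}

\subsection{Prime modules with many self-extensions}

\begin{Lem}\label{Lem:strip}
Assume that $\fg$ is not of type $A_1^{(1)}$, and let $e\geq6$. For a suitable reduced word and large $l$, the quiver $Q_l$ has a connected mutation-infinite full subquiver consisting of $2e$ mutable vertices.
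\end{Lem}

\begin{proof}
Choose a reduced word adapted to an orientation of the Dynkin diagram of $\sg$, and choose two adjacent nodes. The sequence $(i_k)$ is again adapted to this orientation, so the two letters alternate in it. Let $s_1<\cdots<s_{2e}$ be consecutive occurrences of these letters that are mutable in $Q_l$. The arrows among them are $s_a\to s_{a+1}$ and $s_{a+2}\to s_a$. So this subquiver is connected.

Its first six vertices form the quiver of the Grassmannian $\mathrm{Gr}(3,7)$, which is mutation equivalent to an orientation of $E_6$ \cite{Sco}. By the classification in \cite{FST}, a connected mutation-finite quiver with more than ten vertices comes from a triangulated surface. Such a quiver has no full subquiver mutation equivalent to $E_6$. Since $2e>10$, our subquiver is mutation-infinite.
\end{proof}

\begin{Thm}\label{Thm:main}
Assume that $\fg$ is not of type $A_1^{(1)}$, and let $n,N\geq2$. There is a prime module $V\in\scC_\fg$ such that $D_V$ surjects onto $\bk[t_1,\ldots,t_n]/(t_1,\ldots,t_n)^N$. Consequently:
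\begin{itemize}
\item[(i)] $\dim\Ext^1_{\scC_\fg}(V,V)$ is unbounded as $V$ ranges over the prime modules;
\item[(ii)] every finite-dimensional local algebra is a quotient of $D_V$ for some prime module $V$.
\end{itemize}
\end{Thm}

\begin{proof}
By Lemma \ref{Lem:strip}, we can apply Proposition \ref{Prop:fork} with $r=2n-1$ to the initial quiver of $\scC^{[1,l]}$, for large $l$. We obtain a monoidal seed and mutable vertices $k_1,\ldots,k_{2n-1}$ satisfying (W1) and (W2), with $b_{k_ik_j}\geq N$ for $i<j$.

At least $n$ of these vertices have the same sign. Conditions (W1) and (W2) pass to subsequences, so $n$ such vertices form a wild snake. Let $V$ be its snake module. It is prime by Proposition \ref{Prop:prime}. All defining relations of the ring $A$ in Theorem \ref{Thm:deform} lie in $(t_1,\ldots,t_n)^N$, so that theorem gives the required surjection.

Assertion (i) follows by comparing tangent spaces. Assertion (ii) follows because every finite-dimensional local algebra is a quotient of $\bk[t_1,\ldots,t_n]/(t_1,\ldots,t_n)^N$ for some $n$ and $N$.
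\end{proof}

\end{document}
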